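\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}

\title{Generators of the chiral algebra of superconformal QCD}
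\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the chiral algebra of $SU(N)$ gauge theory with $2N$ flavors is
strongly generated by its flavor currents, baryons and antibaryons, for every
$N\geq 2$. This was conjectured by Beem, Lemos, Liendo, Peelaers, Rastelli and
van Rees. The proof also determines the $R$-filtration. For any number of
flavors, it gives generators of the classical BRST cohomology in ghost number
zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Beem, Lemos, Liendo, Peelaers, Rastelli and van Rees \cite{BLL} attached a
vertex algebra, called the chiral algebra, to each four-dimensional
$\mathcal{N}=2$ superconformal field theory. For a gauge theory their
construction is mathematically precise: the chiral algebra is the relative BRST
cohomology of a $\beta\gamma$-system. Its Euler characteristic, the Schur index,
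is given by an integral over the gauge group. The cohomology itself is much
harder to reach, and the definition does not even show that it is finitely
generated.

The basic example is superconformal QCD, with gauge group $SU(N)$ and $2N$
fundamental flavors. Here some cocycles are visible at once. The mesons form an
affine $\mathfrak{gl}_{2N}$ current algebra, and the baryons and antibaryons are
determinants of conformal weight $N/2$. It was conjectured in
\cite[Section~5.2]{BLL} that these fields generate the whole chiral algebra. For
$N=2$, Arakawa \cite{Ara} identified the chiral algebra with the simple affine
vertex algebra $L_{-2}(\mathfrak{so}_8)$. To our knowledge, the conjecture has
remained open for $N\geq 3$.

The BRST complex has a classical limit which makes sense for any number of
flavors. It computes the perturbative local operators of the
holomorphic-topological twist \cite{OY}. Khan \cite{Kha} recently determined
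this classical cohomology for $SU(2)$ without matter. He regards the positions
of the fields as coordinates on a configuration space, and combines Teleman's
factorization theorem \cite{Tel} with a depth argument.

In this paper we prove the conjecture for all $N$
(Theorem~\ref{thm:main}). The same theorem describes the $R$-filtration of
\cite{BR}: it is obtained by giving degree $1$ to the mesons and to the stress
tensor, and degree $N/2$ to the baryons and antibaryons. The classical statement
for any number of flavors is Theorem~\ref{thm:classical}.

The proof rests on one property of the current algebra $\mathfrak{sl}_N[z]$. Let
$V=\CC^N$. A tensor product of copies of $V[z]$ and $V^*[z]$ has no higher
relative homology (Theorem~\ref{thm:acyclic}). We then split each adjoint field
into a vector at a point $x$ and a covector at a point $y$. This raises the
homological dimension by at most one, and the classes in top degree are detected
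by contracting the vector with the covector at $x=y$. That contraction is the
ghost stress tensor.

\subsection{Outline}
\begin{itemize}
\item Section~\ref{sec:va} recalls the BRST complex, its basic cocycles, its
  self-duality and its classical limit.
\item Section~\ref{sec:current} studies the homology of $\mathfrak{sl}_N[z]$
  with coefficients placed at one point, at several points and at moving
  points. It is independent of Section~\ref{sec:va}.
\item Section~\ref{sec:gen} proves the two generation theorems and ends with a
  comparison with earlier work.
\end{itemize}

\section*{Conventions}
The ground field is $\CC$. We fix $N\geq 2$ and set $V=\CC^N$ and
$\g=\mathfrak{sl}(V)$. The matrix units are $e_{uv}$. We choose a basis
$(\tau^a)$ of $\g$, orthonormal for the trace form, and write
$[\tau^a,\tau^b]=f^{abc}\tau^c$. Repeated indices of this kind are summed. We
put
\[
\fa=\g[z],\qquad \fu_m=z^m\g[z],\qquad \fu=\fu_1 .
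\]
The number of flavors is $n$. A prime denotes the derivative with respect to
$z$.

Some elements \emph{strongly generate} a vertex algebra if it is spanned by the
normally ordered monomials in these elements and their derivatives.

\section{Vertex algebra preliminaries}\label{sec:va}

\subsection{The BRST complex}
Until Section~\ref{sec:classical-limit} we take $n=2N$. Consider an
$N\times n$ matrix $\gamma$ and an $n\times N$ matrix $\beta$ of even free
fields, and odd free fields $b=b^a\tau^a$ and $c=c^a\tau^a$, with
\[
\beta_{iu}(z)\gamma_{vj}(w)\sim\frac{\delta_{ij}\delta_{uv}}{z-w},
\qquad
b^a(z)c^b(w)\sim\frac{\delta^{ab}}{z-w}.
\]
The conformal weights of $\beta,\gamma,b,c$ are $\frac12,\frac12,1,0$, and their
ghost numbers are $0,0,-1,1$. A field $\phi$ of weight $\Delta$ is expanded as
$\sum_m\phi_mz^{-m-\Delta}$. The stress tensor is
\[
T=T_{\mathrm{m}}+T_{\mathrm{gh}},\qquad
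T_{\mathrm{m}}=\tfrac12\no{\tr(\beta\gamma'-\beta'\gamma)},\qquad
T_{\mathrm{gh}}=-\no{\tr(bc')}.
\]
The fields $J^a=-\no{\tr(\beta\tau^a\gamma)}$ form an affine $\g$-current
algebra of level $-2N$. At this level the operator
\[
Q=\operatorname{Res}_z\Bigl(c^aJ^a-\tfrac12f^{abc}\no{c^ac^bb^c}\Bigr)
\]
squares to zero \cite{FGZ}. It is an odd derivation of ghost number $1$.

Let $\cF$ be the part of the Fock space killed by all the zero modes $b^a_0$. It
is freely generated from the vacuum by the negative modes of the four fields,
which we call \emph{letters}. The invariants $\cC=\cF^{\g}$ form a vertex
subalgebra which is stable under $Q$. Each of its weight spaces is
finite-dimensional.

\begin{dfn}[\cite{BLL}]
The \emph{chiral algebra of $SU(N)$ superconformal QCD} is
\[
\cV_N=\bigoplus_{j\in\ZZ}H^j(\cC,Q),
\]
where $j$ is the ghost number.
\end{dfn}

\subsection{Mesons and baryons}
The \emph{mesons}, or flavor currents, are the entries of the $n\times n$ matrix
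$M=\no{\beta\gamma}$. The \emph{baryons} $B_I$ and the \emph{antibaryons}
$\widetilde B_I$ are the $N\times N$ minors of $\gamma$ and of $\beta$. Here $I$
runs over the sets of $N$ flavors. These fields commute with the $J^a$, so they
are cocycles in $\cC$. So is $T$.

The next lemma is well known; see \cite{BLL}, and \cite{KS} for the homotopy.

\begin{lem}\label{lem:sugawara}
In $\cC$ one has
\[
2N\,T=\no{\tr M^2}-\tfrac1N\no{(\tr M)^2}-Q(\no{b^aJ^a}).
\]
\end{lem}

\begin{proof}
Let $A=\no{\gamma\beta}$. By Wick's theorem, $\no{\tr A^2}$ and $\no{\tr M^2}$
have the same quartic term. Their quadratic terms are $2NT_{\mathrm m}$ and
$2nT_{\mathrm m}$ respectively. Since $n=2N$ and
$\no{\tr A^2}=\no{J^aJ^a}+\frac1N\no{(\tr M)^2}$, we get
\[
2N\,T_{\mathrm m}=\no{\tr M^2}-\tfrac1N\no{(\tr M)^2}-\no{J^aJ^a}.
\]
Next,
\[
Qb^a=J^a-f^{abc}\no{c^bb^c},\qquad QJ^a=-2N(c^a)'+f^{bac}c^bJ^c .
\]
The terms containing structure constants cancel in $Q(\no{b^aJ^a})$, which is
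therefore equal to $\no{J^aJ^a}+2NT_{\mathrm{gh}}$.
\end{proof}

\subsection{Duality}
Let $\sigma$ be the anti-automorphism of the algebra of nonzero modes given by
\[
\gamma_m\mapsto\gamma_{-m},\qquad \beta_m\mapsto-\beta_{-m},\qquad
b_m\mapsto b_{-m},\qquad c_m\mapsto c_{-m}.
\]
It reverses products with no Koszul sign. There is a unique bilinear form on
$\cF$ with $(1,1)=1$ and $(xu,v)=(u,\sigma(x)v)$. The following is a case of the
Poincar\'e duality of \cite{FGZ}.

\begin{lem}\label{lem:duality}
In each conformal weight, this form induces a perfect pairing between
$H^j(\cC,Q)$ and $H^{-j}(\cC,Q)$.
\end{lem}

\begin{proof}
The form is nondegenerate because $\cF$ is an irreducible module over the
nonzero modes. Different weights are orthogonal, and ghost number $j$ pairs with
ghost number $-j$. The form is $\g$-invariant, so it remains nondegenerate on
$\cC$.

On $\cC$, the operator $Q$ agrees with the sum $Q'$ of those of its terms which
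contain no ghost zero mode. We have $\sigma(J^a_m)=-J^a_{-m}$, and reversing
three anticommuting ghost modes produces a minus sign. Hence $\sigma(Q')=-Q'$,
and $Q$ is skew-adjoint on $\cC$.
\end{proof}

\subsection{The classical limit}\label{sec:classical-limit}
Now let $n\geq0$ be arbitrary. We regard $\gamma(z),\beta(z),b(z),c(z)$ as
matrices of formal power series, with $c(0)=0$. Their Taylor coefficients are
independent supercommuting variables, still called letters. Let $\cA$ be the
algebra of $\g$-invariant polynomials in the letters. It has two anticommuting
differentials, the odd derivations defined by
\begin{gather*}
d\gamma=c\gamma,\qquad d\beta=-\beta c,\qquad dc=c^2,\qquad db=cb+bc,\\
\kappa b=\mu,\qquad \kappa\gamma=\kappa\beta=\kappa c=0 .
\end{gather*}
Here the moment map $\mu$ is the traceless part of $\gamma\beta$. The
\emph{classical BRST complex} is $(\cA,d+\kappa)$.

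Let $\cA^p_{s,r}$ be the subspace of degree $s$ in the letters from $\beta$ and
$\gamma$, of degree $r$ in those from $b$, and of degree $p$ in those from $c$.
Its ghost number is $p-r$. The differential $d$ preserves $s$ and $r$, and
$\kappa$ changes $(s,r)$ to $(s+2,r-1)$.

The series $M$, $B_I$ and $\widetilde B_I$ are defined as before, and are killed
by $d$ and by $\kappa$. We also put
\[
X=\tr(bc'),\qquad \Theta=\tr(\beta\gamma')-X .
\]
One computes $dX=0$ and $\kappa X=\tr(\beta c'\gamma)=d\tr(\beta\gamma')$. Thus
$(d+\kappa)\Theta=0$.

For $n=2N$, we identify $\cC$ with $\cA$ as a vector space by matching the
letters. We call $s+3r$ the \emph{order} of a monomial, and $s/2+r$ its
\emph{$R$-degree}. A term is \emph{subleading} with respect to another one if it
has strictly smaller order and no larger $R$-degree.

\begin{lem}\label{lem:leading}
Let $n=2N$.
\begin{enumerate}
\item For $v\in\cA^p_{s,r}$, the difference between $Qv$ and $-dv$ consists of
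  terms subleading with respect to $v$.
\item The normally ordered product of homogeneous elements is their
  supercommutative product plus subleading terms.
\item The stress tensor is $-X(0)$ plus subleading terms.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Wick's theorem. The terms of $Qv$ with one contraction add up to
$-(d+\kappa)v$. The terms with more contractions change $(s,r)$ by $(-2,0)$,
$(0,-1)$, $(-2,-1)$ or $(0,-2)$. This gives (1). In a normally ordered product,
each contraction changes $(s,r)$ by $(-2,0)$ or $(0,-1)$, which gives (2).
Finally, $T_{\mathrm{gh}}=-X(0)$ has $(s,r)=(0,1)$, and $T_{\mathrm m}$ has
$(s,r)=(2,0)$.
\end{proof}

\begin{dfn}
For $\rho\in\frac12\ZZ$, let $F_\rho\subseteq H^0(\cC,Q)$ be the space of classes
which have a representative whose terms all have $R$-degree at most $\rho$.
\end{dfn}

In ghost number zero, the $R$-degree is half the number of letters. So
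$F_\bullet$ is the $R$-filtration of \cite{BR}, as inherited from the free
theory.

\section{Homology of the current algebra}\label{sec:current}

For an $\fa$-module $E$ on which $\g$ acts locally finitely, we write
\[
H_p(E)=H_p(\fa,\g;E)=H_p(\fu;E)^{\g}.
\]
This is the homology of the Chevalley--Eilenberg complex
$C_p(E)=(\Lambda^p\fu\otimes E)^\g$. It does not change if $E$ is twisted by a
translation $z\mapsto z+a$.

\subsection{One point}
Let $E_{k,l}=V^{\otimes k}\otimes(V^*)^{\otimes l}$, with $\fa$ acting by
evaluation at $0$. Then $H_p(E_{k,l})=(H_p(\fu)\otimes E_{k,l})^\g$.

We use the following consequence of the theorem of Garland and Lepowsky
\cite{GL}. Each $H_p(\fu)$ is finite-dimensional. If the irreducible
representation with highest weight $\lambda=(\lambda_1\geq\dots\geq\lambda_N)
\in\ZZ^N$ occurs in the $\g$-module $H_p(\fu)$ or in its dual, then the integers
$i-\lambda_i$ are distinct modulo $N$, and
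\begin{equation}\label{eq:length}
p=\sum_{i<j}\Bigl\lfloor\frac{\lambda_i-\lambda_j+j-i}{N}\Bigr\rfloor .
\end{equation}
The right side is the length of the affine Weyl group element attached to
$\lambda$. In particular, $H_p(\CC)=0$ for $p>0$.

\begin{dfn}
The pairs $(1,1)$, $(N,0)$ and $(0,N)$ are called \emph{elementary}.
\end{dfn}

\begin{lem}\label{lem:one-point}
Let $(k,l)\neq(0,0)$ and suppose that $H_p(E_{k,l})\neq0$. Then $p\leq k+l-1$.
If equality holds, then $(k,l)$ is elementary.
\end{lem}

\begin{proof}
Some highest weight $\lambda$ of the $GL(V)$-module $E_{k,l}$ satisfies the
conditions above. Its size $|\lambda|=\sum_i|\lambda_i|$ is at most $k+l$ and
has the parity of $k+l$. The formula
\[
w(i+mN)=i+mN-\lambda_i\qquad(1\leq i\leq N,\ m\in\ZZ)
\]
defines a bijection of $\ZZ$ with $w(1)<\dots<w(N)$. By \eqref{eq:length}, $p$
is the number of pairs $i<j$ in $\ZZ$ with $w(i)>w(j)$, counted modulo
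simultaneous translation by $N$.

We bound this number in the manner of Diaconis and Graham \cite{DG}. For a fixed
$i$, at most $\max(w(i)-i,0)$ such pairs have $j\leq w(i)$. The other pairs
satisfy $w(j)<w(i)<j$, and for a fixed $j$ there are at most $\max(j-w(j)-1,0)$
of them. Hence
\[
p\leq|\lambda|-\#\{i:\lambda_i>0\}.
\]
The dual weight has the same $p$, so also
$p\leq|\lambda|-\#\{i:\lambda_i<0\}$. It follows that $p\leq k+l-2$, except
possibly when $\lambda=(k,0,\dots,0,-l)$.

In that case, the condition on residues gives $k=Nk_1+\epsilon$ and
$l=Nl_1+\epsilon$ with $\epsilon\in\{0,1\}$. Formula \eqref{eq:length} becomes
$p=(N-1)(k_1+l_1)+\epsilon$. Thus $k+l-p=k_1+l_1+\epsilon$. This is positive,
and it equals $1$ exactly for the elementary pairs.
\end{proof}

\subsection{Several points}
The next lemma also follows from Teleman's theorem \cite{Tel} at level zero. We
give a direct proof.

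\begin{lem}\label{lem:separation}
Let $E$ be a finite-dimensional evaluation module at $0$. Let $E'$ be a tensor
product of finite-dimensional evaluation modules at nonzero points. If
$H_p(E\otimes E')\neq0$, then there are $i,j$ with $i+j=p$, $H_i(E)\neq0$ and
$H_j(E')\neq0$.
\end{lem}

\begin{proof}
The action on $E'$ extends to $\g[z^{\pm1}]$. We first show that $\fa$ acts
trivially on the image of the $\fa$-linear map
\begin{equation}\label{eq:transition}
H_j(\fu_{3m};E')\longrightarrow H_j(\fu_m;E')\qquad(m\geq1).
\end{equation}

Let $\nu$ be a nonzero weight of the diagonal Cartan subalgebra of $\g$. Choose
$u\neq v$ with $\nu(e_{uu}-e_{vv})>0$. Let $\varphi$ be conjugation by the
diagonal matrix with $z^m$ in position $u$ and $1$ elsewhere. This is an
automorphism of $\g[z^{\pm1}]$ which fixes the Cartan subalgebra. The subalgebra
$\fk=\varphi(\fu_{2m})$ satisfies $\fu_{3m}\subseteq\fk\subseteq\fu_m$, so
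\eqref{eq:transition} factors through $H_j(\fk;E')$.

The Lie algebra $\varphi(\g)$ normalizes $\fk$ and acts locally finitely on
$H_j(\fk;E')$. By the representation theory of $\mathfrak{sl}_2$, every vector
of weight $\nu$ in this space lies in the image of $\varphi(e_{uv})=z^me_{uv}$.
But $z^me_{uv}$ belongs to $\fu_m$, so it acts by zero on $H_j(\fu_m;E')$.
Therefore \eqref{eq:transition} kills all nonzero weights. It follows that $\g$
acts trivially on its image, and hence so does $\fa=[\g,\fa]$.

Consequently $K^j=\varinjlim_m H_j(\fu_m;E')^*$ is a trivial $\fa$-module. Take
$\g$-invariants in the Hochschild--Serre spectral sequence of
$\fu_m\subseteq\fu$:
\[
H_i\bigl(\fu/\fu_m;E\otimes H_j(\fu_m;E')\bigr)^\g
\Longrightarrow H_{i+j}(E\otimes E').
\]
Dualize it and pass to the direct limit over $m$. The second page is then the
cohomology of
\[
\varinjlim_m\bigl(\Lambda^\bullet(\fu/\fu_m)^*\otimes E^*\otimes
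H_j(\fu_m;E')^*\bigr)^\g ,
\]
which is the graded dual of $C_\bullet(E)$ tensored with $K^j$. We obtain a first
quadrant spectral sequence
\[
H_i(E)^*\otimes K^j\Longrightarrow H_{i+j}(E\otimes E')^* .
\]
Taking $E=\CC$ shows that $K^j\cong H_j(E')^*$, and the lemma follows.
\end{proof}

\subsection{Moving points}
Let $P=\CC[x_1,\dots,x_k,y_1,\dots,y_l]$ and
\[
W_{k,l}=V[z]^{\otimes k}\otimes V^*[z]^{\otimes l}=E_{k,l}\otimes P .
\]
An element $\xi(z)\in\fa$ acts by $\xi(x_i)$ on the $i$th copy of $V$, and by
$\xi(y_j)$ on the $j$th copy of $V^*$. This action is $P$-linear.

Let $D$ be a partition of the set of $k+l$ variables into blocks. Let
$L_D\subseteq\CC^{k+l}$ be the subspace on which the variables in each block are
equal, and let $\fp_D\subseteq P$ be its ideal. A block has \emph{type} $(k',l')$
if it contains $k'$ of the $x_i$ and $l'$ of the $y_j$.

\begin{dfn}
A \emph{diagram} is a partition whose blocks all have elementary type. For a
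diagram $D$, let
\[
\pi_D\colon W_{k,l}\longrightarrow P/\fp_D
\]
be the map which reduces modulo $\fp_D$ and contracts the tensor factors in each
block, using the natural pairing or the determinant.
\end{dfn}

Each $\pi_D$ is surjective and $\fa$-invariant, so it factors through
$H_0(W_{k,l})$.

\begin{thm}\label{thm:acyclic}
For all $k,l\geq0$ and $p>0$, one has $H_p(W_{k,l})=0$. Moreover, the map
\[
(\pi_D)_D\colon H_0(W_{k,l})\longrightarrow
\bigoplus_{D\text{ a diagram}}P/\fp_D
\]
is injective.
\end{thm}

\begin{proof}
The case $k=l=0$ is known, so assume $k+l>0$. The complex $C_\bullet(W_{k,l})$
consists of nonnegatively graded free $P$-modules. It is therefore homotopy
equivalent to a minimal complex $G$ with $G_p\cong H_p(E_{k,l})\otimes P$. By
Lemma~\ref{lem:one-point}, $G$ is a bounded complex of finitely generated free
modules.

Let $a\in\CC^{k+l}$, and let $D$ be the partition which records the coordinates
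of $a$ that are equal. The fiber of $W_{k,l}$ at $a$ is a tensor product of
evaluation modules at distinct points, one for each block. Lemmas
\ref{lem:one-point} and~\ref{lem:separation}, with induction on the number of
blocks, give
\begin{equation}\label{eq:fiber}
H_p(G|_a)\neq0\quad\Longrightarrow\quad p\leq\codim L_D ,
\end{equation}
with equality only if $D$ is a diagram.

Let $\fp$ be a prime ideal such that $G_\fp$ is not exact. Over the regular local
ring $P_\fp$, this complex is equivalent to a minimal free complex. Let
$\ell(\fp)$ be the top degree of that complex. By semicontinuity,
$H_{\ell(\fp)}(G|_a)\neq0$ at every point $a$ of the variety of $\fp$. A general
such point has a partition $D$ with $\fp_D\subseteq\fp$. So \eqref{eq:fiber}
gives
\begin{equation}\label{eq:height}
\ell(\fp)\leq\hgt\fp ,
\end{equation}
with equality only if $\fp=\fp_D$ for a diagram $D$.

We now use the acyclicity lemma of Peskine and Szpiro \cite[I.1.8]{PS}. It
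implies the following. Over a noetherian local ring of depth at least $\ell$, if
a complex of finite free modules in degrees $0,\dots,\ell$ has homology of finite
length in all positive degrees, then that homology is zero. Suppose that
$\bigoplus_{p>0}H_p(G)\neq0$, and localize at a minimal prime of its support.
This contradicts the acyclicity lemma, by \eqref{eq:height}. The first assertion
follows.

Thus $G$ is a free resolution of $H_0=H_0(W_{k,l})$. If $\fp$ is an associated
prime of $H_0$, the Auslander--Buchsbaum formula gives $\ell(\fp)=\hgt\fp$. Hence
$\fp=\fp_D$ for a diagram $D$. A nonzero submodule of $H_0$ has an associated
prime. It is therefore enough to show that $\pi_D$ is injective on
$(H_0)_{\fp_D}$ for each diagram $D$.

Fix $D$ and let $R=P_{\fp_D}$. For each block, form the polynomial
$\prod(z-t)\in R[z]$, where $t$ runs over the variables of the block. These
polynomials are pairwise comaximal, because differences of variables from
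different blocks are units in $R$. By the Chinese remainder theorem, for each
$\xi\in\fa$ and each block, some element of $\g\otimes R[z]$ acts as $\xi$ on
that block and as zero on the others. All elements of $\g\otimes R[z]$ act by
zero on the coinvariants. So $(H_0)_{\fp_D}$ is a quotient of the localized
tensor product of the coinvariants of the separate blocks.

For an elementary pair $(k',l')$, the $\g$-coinvariants of $E_{k',l'}$ are
one-dimensional. The coinvariants of a block therefore form a cyclic module. Let
$v_1,\dots,v_N$ be the standard basis of $V$. For a block of type $(1,1)$, apply
$z(e_{11}-e_{22})$ to the generator $v_1\otimes v_1^*$. This shows that $x-y$
acts by zero. For a block of type $(N,0)$, apply $z(e_{ii}-e_{jj})$ to the
generator $v_1\otimes\dots\otimes v_N$. This shows that $x_i-x_j$ acts by zero.
Type $(0,N)$ is the same. Hence $(H_0)_{\fp_D}$ is cyclic and killed by $\fp_D$.
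Its surjection $\pi_D$ onto the residue field of $R$ is then an isomorphism.
\end{proof}

\subsection{Adjoint factors}
We now regard $\fa$ as a module over itself. For $r\geq0$ and a diagram $D$,
define
\[
\ev_D\colon\Lambda^r\fu\otimes W_{k,l}\otimes\fa^{\otimes r}
\longrightarrow(P/\fp_D)[t_1,\dots,t_r]
\]
by
\begin{equation}\label{eq:ev}
\ev_D(\xi_1\wedge\dots\wedge\xi_r\otimes w\otimes\eta_1\otimes\dots\otimes\eta_r)
=\pi_D(w)\det\bigl(\tr(\xi_j'(t_i)\eta_i(t_i))\bigr)_{i,j=1}^r .
\end{equation}

\begin{prop}\label{prop:adjoint}
One has $H_p(W_{k,l}\otimes\fa^{\otimes r})=0$ for $p>r$. The maps $\ev_D$ descend
to $H_r(W_{k,l}\otimes\fa^{\otimes r})$, and their common kernel on this space is
zero.
\end{prop}

\begin{proof}
Let $\fe=\End(V)[t]$, with $\xi\in\fa$ acting by the commutator with $\xi(t)$.
The adjoint module is a direct summand of $\fe$, and \eqref{eq:ev} makes sense
for $\eta_i\in\fe$. So we may replace $\fa^{\otimes r}$ by $\fe^{\otimes r}$.

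Let $U=W_{1,1}=\End(V)[x,y]$. The action on $U$ is
$\xi\cdot\eta=\xi(x)\eta-\eta\,\xi(y)$. There is an exact sequence of
$\fa$-modules
\begin{equation}\label{eq:split}
0\longrightarrow U\xrightarrow{\ x-y\ }U\longrightarrow\fe\longrightarrow0 .
\end{equation}
Tensor it with $W_{k,l}\otimes\fe^{\otimes(r-1)}$, and note that
$W_{k,l}\otimes U=W_{k+1,l+1}$. The vanishing for $p>r$ follows from the long
exact sequence by induction on $r$, for all $k$ and $l$ at once. The case $r=0$
is Theorem~\ref{thm:acyclic}.

The same sequence shows that the connecting map
\[
H_r(W_{k,l}\otimes\fe^{\otimes r})\longrightarrow
H_{r-1}(W_{k+1,l+1}\otimes\fe^{\otimes(r-1)})
\]
is injective, and that its image is killed by $x-y$. This map is linear over the
polynomial variables of all the other factors. Iterating it, we get an injection
\[
\delta\colon H_r(W_{k,l}\otimes\fe^{\otimes r})\longrightarrow H_0(W_{k+r,l+r})
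\]
whose image is killed by $x_{k+i}-y_{l+i}$ for $1\leq i\leq r$.

Let $D'$ be a diagram on the $k+l+2r$ variables. The target of $\pi_{D'}$ is an
integral domain. Hence $\pi_{D'}\delta=0$ unless $x_{k+i}$ and $y_{l+i}$ lie in
the same block of $D'$ for every $i$. Such a block has type $(1,1)$. So $D'$ is
obtained from a diagram $D$ on the original variables by adding these $r$ blocks.
By Theorem~\ref{thm:acyclic}, the maps $\pi_{D'}\delta$ for these $D'$ have no
common kernel.

It remains to identify them. The section $\eta(t)\mapsto\eta(y)$ of
\eqref{eq:split} is $\g$-equivariant. Its failure to commute with $\xi\in\fa$ is
$(\xi(x)-\xi(y))\eta(y)$. On chains, the connecting map is thus an alternating
sum over $j$ of terms which remove $\xi_j$ from the exterior product and replace
$\eta$ by
\[
\frac{\xi_j(x)-\xi_j(y)}{x-y}\,\eta(y).
\]
Contracting the new block at $x=y=t$ turns this into $\tr(\xi_j'(t)\eta(t))$.
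After $r$ steps we obtain $\pi_{D'}\delta=\pm\ev_D$.
\end{proof}

\section{Generators}\label{sec:gen}

\subsection{The leading differential}
In this subsection $n\geq0$ is arbitrary.

\begin{prop}\label{prop:leading}
One has $H^p(\cA_{s,r},d)=0$ for $p>r$. The space $H^r(\cA_{s,r},d)$ is spanned by
the products of Taylor coefficients of $M$, $B_I$, $\widetilde B_I$ and $X$ which
lie in $\cA^r_{s,r}$.
\end{prop}

\begin{proof}
The letters from $\gamma$, $\beta$, $b$ and $c$ are coordinates on
$V[z]^{\oplus n}$, $V^*[z]^{\oplus n}$, $\fa$ and $\fu$. Up to sign,
$(\cA_{s,r},d)$ is therefore the graded dual of $C_\bullet(E)$, where
\[
E=\bigoplus_{k+l=s}\Sym^k\bigl(V[z]^{\oplus n}\bigr)\otimes
\Sym^l\bigl(V^*[z]^{\oplus n}\bigr)\otimes\Lambda^r\fa .
\]
Symmetrization and antisymmetrization exhibit $E$ as a direct summand of a sum of
modules $W_{k,l}\otimes\fa^{\otimes r}$. There is one such module for each
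assignment of flavors to the $k+l$ factors. The vanishing now follows from
Proposition~\ref{prop:adjoint}.

All graded pieces are finite-dimensional. So the same proposition shows that
$H^r(\cA_{s,r},d)$ is spanned by the restrictions to $C_r(E)$ of the coefficients
of the polynomials $\ev_D$. Fix a diagram $D$ and an assignment of flavors. A
block of type $(1,1)$ contributes an entry of $M$, evaluated at the variable of
that block. A block of type $(N,0)$ or $(0,N)$ contributes a baryon or an
antibaryon up to sign, or zero if a flavor is repeated. The determinant in
\eqref{eq:ev} contributes $X(t_1)\cdots X(t_r)$. Up to a scalar, the restriction
of $\ev_D$ is the product of these series.
\end{proof}

\subsection{Superconformal QCD}

\begin{thm}\label{thm:main}
Let $N\geq2$.
\begin{enumerate}
\item The chiral algebra $\cV_N$ is concentrated in ghost number zero.
\item It is strongly generated by the mesons $M_{ij}$, the baryons $B_I$ and the
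  antibaryons $\widetilde B_I$.
\item Give degree $1$ to $M_{ij}$, to $T$ and to their derivatives. Give degree
  $N/2$ to $B_I$, to $\widetilde B_I$ and to their derivatives. Then $F_\rho$ is
  spanned by the normally ordered monomials in these fields of total degree at
  most $\rho$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $S_\rho\subseteq\cC$ be the span of the monomials in (3). Its elements are
cocycles of ghost number zero. By Lemma~\ref{lem:leading}, their terms have
$R$-degree at most $\rho$.

Let $v\in\cC$ be a cocycle of ghost number $j\geq0$ whose terms have $R$-degree
at most $\rho$. We claim that $v$ is exact if $j>0$, and is cohomologous to an
element of $S_\rho$ if $j=0$. We argue by induction on the largest order $m$ of a
term of $v$.

By Lemma~\ref{lem:leading}(1), each component $v_{s,r}\in\cA^{r+j}_{s,r}$ with
$s+3r=m$ is killed by $d$. Proposition~\ref{prop:leading} gives
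\[
v_{s,r}=g_{s,r}+dy_{s,r},\qquad y_{s,r}\in\cA_{s,r}^{r+j-1}.
\]
Here $g_{s,r}=0$ if $j>0$. If $j=0$, then $g_{s,r}\in\cA^r_{s,r}$ is a linear
combination of products of Taylor coefficients of $M$, $B_I$, $\widetilde B_I$
and $X$. In these products, replace $X$ by $-T$ and multiplication by normally
ordered multiplication. By Lemma~\ref{lem:leading}, the result
$\hat g_{s,r}\in S_\rho$ equals $g_{s,r}$ plus subleading terms. Summing over the
nonzero components of order $m$, we get a cocycle
\[
v-\sum\bigl(\hat g_{s,r}-Qy_{s,r}\bigr)
\]
whose terms have order less than $m$ and $R$-degree at most $\rho$. Orders are
nonnegative integers, so the claim follows.

The case $j=0$ is (3). The case $j>0$, together with Lemma~\ref{lem:duality},
gives (1). Hence $\cV_N$ is strongly generated by $M$, $B_I$, $\widetilde B_I$
and $T$.

It remains to remove $T$. Let $\cV'$ be the span of the vectors obtained from the
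vacuum by repeatedly taking normally ordered products on the left with mesons,
baryons, antibaryons and their derivatives. We show that $\cV'=\cV_N$ by induction
on the conformal weight. The only case to check is a vector $T_{-k}u$, with
$k\geq2$ and $u$ of smaller weight. By Lemma~\ref{lem:sugawara}, $T_{-k}$ acts on
$\cV_N$ as a sum of normally ordered products of two meson modes whose indices add
up to $-k$. In each product, the left mode has negative index. It is applied to a
vector of smaller weight than $T_{-k}u$, which lies in $\cV'$. Thus
$T_{-k}u\in\cV'$, and (2) follows.
\end{proof}

\begin{rmk}
None of the generators in (2) can be omitted. Grade $\cC$ by the charge for which
$\gamma$ has charge $1$ and $\beta$ has charge $-1$. In ghost number $-1$, the
complex $\cC$ vanishes in weight $1$ and charge $0$, and also in weight $N/2$ and
charge $\pm N$. So the generators are linearly independent in cohomology. No
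derivative of a generator, and no product of two or more generators or their
derivatives, has one of these weights and charges.
\end{rmk}

\begin{cor}\label{cor:simple}
The vertex algebra $\cV_N$ is simple.
\end{cor}

\begin{proof}
A proper ideal is graded by conformal weight, and it vanishes in weight zero. Up
to sign, $\sigma$ sends each mode of a meson, baryon or antibaryon to a mode of
the same field. By Theorem~\ref{thm:main}, these modes generate $\cV_N$ from the
vacuum. Hence a proper ideal is orthogonal to all of $\cV_N$, and it is zero by
Lemma~\ref{lem:duality}.
\end{proof}

\subsection{Any number of flavors}
Let $\CC[J_\infty\mu^{-1}(0)]$ be the polynomial ring in the letters from $\beta$
and $\gamma$, modulo the Taylor coefficients of $\mu$. It is the coordinate ring
of the arc scheme of the zero fiber of the moment map.

\begin{thm}\label{thm:classical}
Let $N\geq2$ and $n\geq0$.
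\begin{enumerate}
\item The cohomology of $(\cA,d+\kappa)$ vanishes in positive ghost number. In
  ghost number zero, it is generated as an algebra by the Taylor coefficients of
  $M$, $B_I$, $\widetilde B_I$ and $\Theta$.
\item If $n\geq2N-1$, it also vanishes in negative ghost number. In that case the
  continuous relative cohomology $H^p(\fa,\g;\CC[J_\infty\mu^{-1}(0)])$ is zero
  for $p>0$. For $p=0$, it is generated by the Taylor coefficients of $M$, $B_I$,
  $\widetilde B_I$ and $\tr(\beta\gamma')$.
\end{enumerate}
\end{thm}

\begin{proof}
The differential $\kappa$ lowers the order $s+3r$, and the part of highest order
of $\Theta$ is $-X$. So the induction on the order in the proof of
Theorem~\ref{thm:main} gives (1).

For (2), we show that the Taylor coefficients of $\mu$ form a regular sequence.
Label the flavors by $2,\dots,n+1$. Give all the coefficients of $\gamma_{ui}$
the weight $-(i-2u)^2$, and all those of $\beta_{iv}$ the weight $-(i-2v)^2$. The
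sum of these weights is largest exactly at $i=u+v$, which is one of the labels.
So the part of largest weight of $(\gamma\beta)_{uv}$ is
$\gamma_{u,u+v}\,\beta_{u+v,v}$. These $N^2$ products involve $2N^2$ different
series.

For two series $f$ and $g$, the equations $fg\equiv0\pmod{z^m}$ define a union of
linear spaces of codimension $m$. Passing to parts of largest weight cannot lower
the dimension of the zero set. Hence the $mN^2$ coefficients of $\gamma\beta$
modulo $z^m$ define a variety of codimension $mN^2$. They are homogeneous, so they
form a regular sequence. After a linear change, this sequence contains the
coefficients of $\mu$ modulo $z^m$, which are then regular as well.

The cohomology of $\kappa$ is therefore concentrated in $r=0$. With the
differential induced by $d$, it is the continuous relative cochain complex of
$(\fa,\g)$ with coefficients in $\CC[J_\infty\mu^{-1}(0)]$. This complex lives in
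nonnegative degrees, and $\Theta$ maps to $\tr(\beta\gamma')$. Now (2) follows
from (1).
\end{proof}

\subsection{Related work}

For $N=2$, the mesons, baryons and antibaryons all have weight $1$, and they span
$\mathfrak{so}_8$ at level $-2$ \cite{BLL}. Theorem~\ref{thm:main} and
Corollary~\ref{cor:simple} then recover the isomorphism
$\cV_2\cong L_{-2}(\mathfrak{so}_8)$ of \cite{Ara}. That paper also proves
cohomology vanishing and simplicity for the genus zero chiral algebras of class
$\mathcal S$. The main contribution here lies in parts (2) and (3) of
Theorem~\ref{thm:main}. A recipe which recovers the Macdonald index by assigning
degrees to generators was proposed by Song \cite{Son} and discussed in \cite{BR}.
Part (3) is a statement of this kind. Note that $T$ must be kept there, although
it is a composite field.

The dual of the injectivity in Theorem~\ref{thm:acyclic} is the first fundamental
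theorem for arc spaces of $SL_N$, which is known from the work of Linshaw, Schwarz
and Song \cite{LSS,LS}. It is the case $p=r=0$ of
Proposition~\ref{prop:leading}. The vanishing in Theorem~\ref{thm:acyclic} is
closely related to filtrations by global Weyl modules \cite{CI,FKM}. We proved
both assertions together because they follow from the single estimate
\eqref{eq:height}.

The idea of applying the acyclicity lemma on the space of positions of the fields
is taken from Khan \cite{Kha}. He computes all of $H^\bullet(\cA,d+\kappa)$ for
$N=2$ and $n=0$, including the relations. His answer has an odd generator
$\tr b^3$ of ghost number $-3$, so Theorem~\ref{thm:classical}(2) needs a lower
bound on $n$. We do not determine the relations among our generators, nor the
classical cohomology in negative ghost number when $n<2N-1$.

\end{document}
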